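\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\mm}{\mathfrak m}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Af}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Multiplicity bounds over local rings]{Bounds for multiplicities and Hilbert coefficients over local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

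\begin{abstract}
We prove the lower bound of the multiplicity conjecture without a grading, for all Cohen--Macaulay modules over regular local rings, and we determine the modules that attain it. We also bound the higher Hilbert coefficients and extend the multiplicity bound to singular rings.
\end{abstract}
\maketitle

\section*{Introduction}

Let $(R,\mm,K)$ be a regular local ring and $M$ a Cohen--Macaulay $R$-module of dimension $d$ and codimension $s\geq 1$. The Hilbert coefficients of $M$ are the integers $e_i(M)$ with
\[
\ell(M/\mm^{j+1}M)=\sum_{i=0}^d(-1)^ie_i(M)\binom{j+d-i}{d-i}\quad\text{for } j\gg0,
\]
and $e(M)=e_0(M)$ is its multiplicity. Choose bases in the minimal free resolution
\[
F\colon\quad 0\To R^{\beta_s}\stackrel{\varphi_s}{\To}\cdots\To R^{\beta_1}\stackrel{\varphi_1}{\To}R^{\beta_0}\To0
\]
of $M$, write $\ord$ for the $\mm$-adic order, and put
\begin{equation}\label{shifts}
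d_{0j}=0,\qquad d_{pj}=\min_k\{d_{p-1,k}+\ord\,(\varphi_p)_{kj}\},\qquad m_p=\min_jd_{pj}.
\end{equation}
For a graded module generated in degree $0$ and homogeneous bases, the $m_p$ are the usual minimal shifts. In general $m_p\geq a_1+\dots+a_p$ if the entries of each $\varphi_p$ lie in $\mm^{a_p}$. Our main result is the inequality
\begin{equation}\label{main}
e(M)\ \geq\ \beta_0\,\frac{m_1m_2\cdots m_s}{s!}.
\end{equation}

For graded modules this is the lower bound in the multiplicity conjecture of Herzog, Huneke and Srinivasan \cite{HS}. Herzog and Zheng \cite{HZ} extended that conjecture to all Hilbert coefficients. Both statements follow from the decomposition of graded Betti diagrams conjectured by Boij and S\"oderberg \cite{BS} and proved by Eisenbud and Schreyer \cite{ES}. One cannot obtain (\ref{main}) by applying the graded bound to the associated graded module $\gr M$. That module need not be Cohen--Macaulay, and when it is, its minimal shifts may be smaller than the $m_p$.

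Section 1 contains the proof of (\ref{main}), in all characteristics. The same argument turns each of the Herzog--K\"uhl equations \cite{HK} into an inequality valid for all $M$. In Section 2 we show that (\ref{main}) is an equality if and only if $\gr M$ is Cohen--Macaulay with a pure resolution. Section 3 treats the lower bounds of Herzog and Zheng when $K$ has characteristic zero. They hold for $e_1$ and $e_2$, they hold for all $e_i$ if $\depth\gr M\geq d-1$, and they fail for $e_3$ in general. In Section 4 we allow arbitrary $\mm$-primary ideals in complete intersections containing a field, and, with Dutta multiplicities, in Cohen--Macaulay rings of prime characteristic.

The closest earlier result is an estimate in OpenAI's proof of Lech's conjecture \cite[Section 2]{O}. In our setting it says that $\ell(M)\geq a^s(\beta_0-A_s\sum_p\beta_p/a)$, with a constant $A_s$, if $M$ has finite length and all the $\varphi_p$ have entries in $\mm^a$. It is proved there for more general rings and length functions than ours. The bound (\ref{main}) has no error term and allows a different shift for each basis element. The idea of tensoring a resolution with a supernatural bundle is due to Eisenbud and Schreyer \cite{ES}, see also \cite{EE}. It is applied to nongraded complexes in \cite{O}, by means of an Euler characteristic on the blowup and bundles on $\PP^{s-1}$. We use bundles on $\PP^s$ and count generators of a module over $R[z]$. Local modules for which $\gr M$ has a pure resolution are studied in \cite{P} and \cite{ABJ}. We claim no priority for asking about a local multiplicity bound; as far as we recall, the question goes back to Herzog and Srinivasan.

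\section{The multiplicity of a module over a local ring}

Let $(R,\mm,K)$ be a Cohen--Macaulay local ring, $I$ an $\mm$-primary ideal, and $M$ a Cohen--Macaulay module of finite projective dimension $s\geq1$ with minimal free resolution $F$. A power of an ideal with exponent $\leq0$ means the whole ring. Given bases of the $F_p$, we call integers $d_{pj}$ \emph{shifts for $I$} if
\[
(\varphi_p)_{kj}\in I^{\,d_{pj}-d_{p-1,k}}\quad\text{for all } p,j,k.
\]
Let $0\leq i\leq s$. A sequence of integers $c_0\leq c_1\leq\dots\leq c_s$ is \emph{$i$-admissible for $I$} if there are bases and shifts for $I$ such that
\[
d_{pj}\leq c_p\ \text{ for } p\leq i\qquad\text{and}\qquad d_{pj}\geq c_p\ \text{ for } p\geq i.
\]
Thus $(0,m_1,\dots,m_s)$ is $0$-admissible for $\mm$. If each $\varphi_p$ has entries in $I^{a_p}$, with $a_p\geq0$, then $c_p=a_1+\dots+a_p$ defines a sequence which is $i$-admissible for every $i$. We write $e(I,M)$ for the multiplicity of $M$ with respect to $I$.

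\begin{Theorem}\label{parameter}
Suppose that $I$ is generated by a system of parameters of $R$, and let $(c_0,\dots,c_s)$ be $i$-admissible for $I$. Then
\begin{equation}\label{general}
e(I,M)\ \geq\ \beta_i\,\frac{e(I,R)}{s!}\prod_{p\neq i}|c_p-c_i|.
\end{equation}
In particular, {\rm(\ref{main})} holds over every regular local ring.
\end{Theorem}

\begin{proof}
After a flat local extension whose maximal ideal is generated by $\mm$, we may assume that $K$ is infinite. Let $d=\dim M=\dim R-s$, and choose general generators $x_1,\dots,x_s,y_1,\dots,y_d$ of $I$. Then $y=y_1,\dots,y_d$ generates a reduction of $I$ modulo $\Ann M$, and it is regular on $R$ and on $M$. Hence $e(I,M)=\ell(M/yM)$, and $F/yF$ resolves $M/yM$ over $R/(y)$. The shifts of $F$ are shifts of $F/yF$, and $e(I,R)=\ell(R/I)$ does not change. So we may assume that $\dim R=s$, that $I=(x_1,\dots,x_s)$, and that $M$ has finite length.

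Let $P=R[X_1,\dots,X_s,z]$ and $\PP^s_R=\Proj P$. A bar denotes reduction modulo $I$. We say that a vector bundle $\cE$ on $\PP^s_R$ has \emph{roots} $\rho_1\leq\dots\leq\rho_s$ if
\[
H^q(\bar\cE(-j))=0\quad\text{unless}\quad\rho_q<j<\rho_{q+1},
\]
where $\rho_0=-\infty$ and $\rho_{s+1}=\infty$. Such bundles are constructed in \cite[Section 6]{ES}, as follows. Take $s+1$ sections of $\cO(1,\dots,1)$ on $(\PP^1_R)^s$ without common zeros, for instance the coefficients of a product of $s$ binary linear forms. They define a map $\pi\colon(\PP^1_R)^s\to\PP^s_R$, which is finite of degree $s!$. It is flat, since it is flat on each fibre over $R$. Put
\begin{equation}\label{bundle}
\cE=\pi_*\cO(\rho_1-1,\dots,\rho_s-1).
\end{equation}
This bundle has rank $s!$. By the K\"unneth formula it has roots $\rho_1,\dots,\rho_s$, and for $\rho_q\leq j\leq\rho_{q+1}$ the $\bar R$-module $H^q(\bar\cE(-j))$ is free of rank $\prod_k|\rho_k-j|$.

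Now let $\cE$ be any bundle, of rank $r$ say, whose roots are the $c_p$ with $p\neq i$. Resolving $\cE^\vee$ by sums of line bundles and dualizing, we obtain a locally split exact sequence
\begin{equation}\label{cores}
0\To\cE\To\cL^0\To\cL^1\To\cdots,
\end{equation}
in which each $\cL^q$ is a finite sum of line bundles $\cO(a)$ with $a\geq c_s$. Let $L$ be the complex of graded free $P$-modules $L^q=\bigoplus_tH^0(\cL^q(t))$. Regard $T=R[z]$ as a $P$-algebra by $X_k\mapsto x_k$, and put
\[
J=(I,z)T,\qquad L_T=L\otimes_PT,\qquad C=F\otimes_RL_T.
\]
The complex $C$ has terms $C^n=\bigoplus_pF_p\otimes L_T^{n+p}$; we call its differential $\partial$. Let $C[a,b]$ be the subquotient complex formed by the summands with $a\leq p\leq b$.

We filter $C$ as follows. The $j$th basis element of $F_p$ and a basis element of $L^q$ of degree $g$ span a copy of $T$ in $C$. In this copy, the elements of \emph{level $\geq t$} are those of $J^{\,t-d_{pj}-g}$. The elements of level $\geq t$ form a subcomplex $C_{\geq t}$, and we put $\gr_tC=C_{\geq t}/C_{\geq t+1}$. Since $x_1,\dots,x_s,z$ is a regular sequence, we have $\gr_JT=\bar P$. Therefore
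\begin{equation}\label{layer}
H^n(\gr_tC[p,p])=\bigoplus_jH^{n+p}(\bar L)_{t-d_{pj}}.
\end{equation}
On $\PP^s_{\bar R}$ the bundle $\cO(a)$ has cohomology only in degrees $0$ and $s$, and only in degree $0$ if $a\geq0$. So (\ref{cores}) gives
\begin{equation}\label{compare}
H^q(\bar L)_t\cong H^q(\bar\cE(t))\quad\text{if } q<s \text{ or } t\geq-c_s.
\end{equation}

Let $Z$ be the $T$-module of cycles of level $\geq0$ in $C[0,i]^0$. Taking the class in $\gr_0$ of the component with $p=i$ defines a map
\[
\theta\colon Z\To W:=H^0(\gr_0C[i,i])=H^i(\bar\cE(-c_i))^{\beta_i},
\]
which kills $JZ$. Let $B$ be the image of $Z$ in $H^0(C)$. By Lemma \ref{key} below, $B$ is a finitely generated $T$-submodule of $M^r[z,z^{-1}]$, and $\theta$ induces a surjection $B/zB\to W$.

For any $R$-module $U$ of finite length and any finitely generated $T$-submodule $B'$ of $U[z,z^{-1}]$ one has
\begin{equation}\label{count}
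\ell(B'/zB')\leq\ell(U).
\end{equation}
Indeed, a composition series of $U$ induces a filtration of $B'$ whose factors are finitely generated $K[z]$-submodules of $K[z,z^{-1}]$, and these are cyclic. We conclude that
\begin{equation}\label{chain}
\ell(W)\leq\ell(B/zB)\leq r\,\ell(M).
\end{equation}
For the bundle (\ref{bundle}) this is (\ref{general}).
\end{proof}

We have used the following properties of $C$.

\begin{Lemma}\label{key}
In the notation of the preceding proof:
\begin{enumerate}
\item[(a)] $H^0(C)$ is the kernel of $M\otimes L^0_T\to M\otimes L^1_T$, and it embeds in $H^0(C)[z^{-1}]\cong M^r[z,z^{-1}]$;
\item[(b)] $\theta$ is surjective;
\item[(c)] $\theta(u)=0$ whenever $u\in Z$ is a boundary in $C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The terms of $L_T$ are free over $R$, so $C\to M\otimes_RL_T$ is a quasi-isomorphism. This gives the first assertion, and shows that $z$ is a nonzerodivisor on $H^0(C)$. The sequence (\ref{cores}) splits on the affine chart $z\neq0$. Hence $L_T[z^{-1}]$ is homotopy equivalent to a projective $T[z^{-1}]$-module of rank $r$, namely the pullback of $\cE$ under $X_k/z\mapsto x_k/z$. This module becomes free modulo $\Ann M$, because $R/\Ann M$ is Artinian and $K[z,z^{-1}]$ is a principal ideal domain.

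For the other two parts we need two vanishing statements. The roots of $\cE$ satisfy $\rho_p\leq c_p\leq\rho_{p+1}$ for all $p$. If $p\leq i$ and $t\geq0$, then $d_{pj}-t\leq c_p\leq\min\{\rho_{p+1},c_s\}$. Thus $H^{p+1}(\bar L)_{t-d_{pj}}=0$ by (\ref{compare}). If $p\geq i$ and $t\leq0$, then $d_{pj}-t\geq\rho_p$ and $p-1<s$. Thus $H^{p-1}(\bar L)_{t-d_{pj}}=0$. From (\ref{layer}) and the long exact cohomology sequences we get
\begin{align}
H^1(\gr_tC[0,b])&=0\quad\text{for } b\leq i,\ t\geq0,\label{up}\\
H^{-1}(\gr_tC[a,s])&=0\quad\text{for } a\geq i,\ t\leq0.\label{down}
\end{align}

(b) Write $D=C[0,i]$. By (\ref{up}) for $b=i-1$, the map $H^0(\gr_0D)\to W$ is surjective. So a given element of $W$ is represented by some $u\in D^0_{\geq0}$ with $\partial u\in D^1_{\geq1}$. If $\partial u\in D^1_{\geq t}$ with $t\geq1$, then by (\ref{up}) we can change $u$ by an element of $D^0_{\geq t}$ so that $\partial u\in D^1_{\geq t+1}$. For large $t$ the Artin--Rees lemma gives $\partial D^0\cap D^1_{\geq t}\subset\partial(D^0_{\geq1})$. A last change by an element of $D^0_{\geq1}$ therefore makes $u$ a cycle. None of these changes affects its class in $W$.

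(c) The image $u'$ of $u$ in $C[i,s]$ lies in the subcomplex $C[i,i]$, and $u'=\partial w$ for some $w\in C[i,s]^{-1}$. Suppose that $w$ has level $\geq t$ with $t<0$. Since $u'$ has level $\geq0$, the class of $w$ in $\gr_t$ is a cycle. By (\ref{down}) we can change $w$ by a boundary so that it has level $\geq t+1$. Hence we may assume that $w$ has level $\geq0$. Then $\theta(u)$ lies in the kernel of $W\to H^0(\gr_0C[i,s])$. This map is injective by (\ref{down}) for $a=i+1$.
\end{proof}

Suppose that $R$ is regular and that each $\varphi_p$ has entries in $\mm^{a_p}$. With $c_p=a_1+\dots+a_p$ the theorem gives
\[
\beta_i\ \leq\ \frac{s!\,e(M)}{\prod_{p\neq i}|c_p-c_i|},\qquad i=0,\dots,s.
\]
For a graded module with pure resolution of type $(c_0,\dots,c_s)$ all of these are equalities \cite{HK,HM}. Such modules exist for every strictly increasing sequence \cite{EFW,ES}, so the bounds are sharp.

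\begin{Remark}
The upper bound of the multiplicity conjecture has no analogue in terms of orders. Let $M=K[[x,y]]/(x^2,xy+y^k)$ with $k\geq3$. For all bases, (\ref{shifts}) gives $d_{11}=d_{12}=2$ and $d_{21}=4$, whereas $\ell(M)=2k$. Note also that the minimal shifts of $\gr M$ are only $2$ and $3$.
\end{Remark}

\section{Modules which attain the bound}

In this section $R$ is regular, and the $m_p$ are defined by (\ref{shifts}). As $F$ is minimal, we have $0<m_1<\dots<m_s$.

A system of shifts for $\mm$ filters a free resolution $F$. The associated graded complex $\gr F$ consists of free modules over the polynomial ring $\gr R$. We use two standard facts, see \cite{RS}. If $\gr F$ is acyclic and all $d_{0j}=0$, then $\gr F$ resolves $\gr M$. Conversely, the minimal graded resolution $G$ of $\gr M$ is the associated graded complex of some filtered free resolution of $M$. If $G$ is pure of type $(0,c_1,\dots,c_s)$, then the $p$th differential of that resolution has entries in $\mm^{c_p-c_{p-1}}$, so the resolution is minimal. No differential of $G$ has a zero column, in any basis. Hence in this case (\ref{shifts}) gives $d_{pj}=c_p$ for all bases, and $\gr F\cong G$; compare \cite{P,ABJ}.

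\begin{Theorem}\label{equality}
Equality holds in {\rm(\ref{main})} if and only if $\gr M$ is Cohen--Macaulay with a pure resolution. The type of this resolution is then $(0,m_1,\dots,m_s)$.
\end{Theorem}

\begin{proof}
If $\gr M$ is Cohen--Macaulay with a pure resolution, then the type is $(0,m_1,\dots,m_s)$ by the preceding remarks. Equality follows from the formula of Huneke and Miller, see \cite[Theorem 1.1]{HZ}.

For the converse we may assume that $K$ is algebraically closed. Suppose first that $M$ has finite length. Here we shall use only that $(0,m_1,\dots,m_s)$ is a strictly increasing $0$-admissible sequence with $s!\,\ell(M)=\beta_0m_1\cdots m_s$. If $s=1$, then $M$ is a sum of $\beta_0$ modules $R/\mm^a$ with $a\geq m_1$, and the assertion is clear. So let $s\geq2$.

Put $N=\gr M$, a module over $K[X_1,\dots,X_s]$. Let $\cN$ be the sheaf on $\PP^s_K$ associated with $N[z]$. It is supported at the point $(0:\dots:0:1)$. Let $\pi\colon(\PP^1_K)^s\to\PP^s_K$ be given by any $s+1$ sections of $\cO(1,\dots,1)$ without common zeros, and let $E=\pi_*\cO(m_1-1,\dots,m_s-1)$. We claim that the natural map
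\begin{equation}\label{ev}
N_0\otimes_KH^0(E)\To H^0(\cN\otimes E)
\end{equation}
is bijective.

Lift the sections to $R$, and run the proof of Theorem \ref{parameter} with $I=\mm$, $i=0$ and the resulting bundle (\ref{bundle}). Then $Z\subset F_0\otimes L_T^0$, the source of (\ref{ev}) is $W$, and $\theta(u)$ is the class of $u$ in $\gr_0$. By assumption both inequalities in (\ref{chain}) are equalities, so $B/zB\cong W$. Let $u\in Z$. Since $\theta(x_ku)=0$, there is $u'\in Z$ such that $x_ku-zu'$ maps to zero in $M\otimes L^0_T$. Passing to $\gr_1$, we see that $X_k\theta(u)-z\theta(u')$ maps to zero in $N[z]\otimes_{\bar P}\bar L^0$. The map $\cN\otimes E\to\cN\otimes\bar\cL^0$ is injective, because (\ref{cores}) is locally split. It follows that the image of (\ref{ev}) is stable under multiplication by each $X_k/z$.

On the other hand, $H^q(E(-q))=0$ for $q\geq1$, since $q\leq m_q$. So $E$ is $0$-regular and hence globally generated. Thus the image of (\ref{ev}) generates $\cN\otimes E$, and (\ref{ev}) is surjective. Both sides have dimension $s!\,\ell(M)$, which proves the claim. By Lemma \ref{pure} below, $N$ has a pure resolution of type $(0,m_1,\dots,m_s)$.

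Now let $d=\dim M$ be arbitrary, and choose $y=y_1,\dots,y_d$ as in the proof of Theorem \ref{parameter}. By the case just treated, $\gr(M/yM)$ has a pure resolution of type $(0,m_1,\dots,m_s)$. So the numbers (\ref{shifts}) for $F/yF$ are all equal to $m_p$ in homological degree $p$. Orders can only increase modulo $y$, and therefore the same is true for $F$. Consequently $\gr F$ reduces, modulo the initial forms of $y$, to the acyclic complex $\gr(F/yF)$. By Nakayama's lemma $\gr F$ is acyclic. It is thus a pure resolution of $\gr M$, and its length is the codimension of $\gr M$.
\end{proof}

The missing step is a statement about graded modules.

\begin{Lemma}\label{pure}
Let $K$ be algebraically closed, $s\geq2$ and $0<m_1<\dots<m_s$. Let $N\neq0$ be a graded $K[X_1,\dots,X_s]$-module of finite length, generated in degree $0$. If {\rm(\ref{ev})} is bijective for every $\pi$, then $N$ has a pure resolution of type $(0,m_1,\dots,m_s)$.
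\end{Lemma}

\begin{proof}
Let $Y=(\PP^1_K)^s$, and let $\Af$ be the affine space of all $s$-tuples $f=(f_1,\dots,f_s)$ of sections of $\cO_Y(1,\dots,1)$. Let $\Af_\delta$ be the closed set of those $f$ whose zero locus $V(f)$ has dimension $\geq\delta$. We first show that
\begin{equation}\label{codim}
\operatorname{codim}\Af_\delta>2\delta\quad\text{for }\delta\geq1.
\end{equation}

Stratify $\Af$ by the numbers $n_k=\dim V(f_1,\dots,f_k)$, where $n_0=s$. We have $n_k=n_{k-1}$ for exactly $n_s$ indices $k$, and $n_k=n_{k-1}-1$ for the others. At an index of the first kind, $f_k$ vanishes on a component of $V(f_1,\dots,f_{k-1})$ of dimension $n_{k-1}$. As $\cO_Y(1,\dots,1)$ is very ample, this imposes at least $n_{k-1}+1\geq n_s+1$ linear conditions on $f_k$. Hence the stratum has codimension at least $n_s(n_s+1)$. This proves (\ref{codim}) for $\delta\geq2$. It also shows that the only stratum of $\Af_1$ that might have codimension $2$ is the one with $n_{s-1}=n_s=1$. But for general $f_1,\dots,f_{s-1}$ the zero locus is an integral curve of degree $s!\geq2$, by Bertini's theorem, and it imposes at least three conditions on $f_s$. Special $f_1,\dots,f_{s-1}$ have codimension at least one and impose at least two conditions. So (\ref{codim}) holds for $\delta=1$ as well.

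Let $G$ be the minimal graded resolution of $N$. Replace each $X_k$ by $f_k$, and each free summand generated in degree $j$ by $\cO_Y(m_1-1-j,\dots,m_s-1-j)$. This gives a complex $\cG$ of vector bundles on $Y\times\Af$, with fibres $\cG_f$. Let $D$ be the derived direct image of $\cG/\cG_0$ on $\Af$, where $\cG_0$ is the term in homological degree $0$. It is a perfect complex, and its formation commutes with base change.

If $V(f)$ is finite, choose a further section which vanishes nowhere on $V(f)$. Together with $f$ it defines a map $\pi$, and $\pi_*\cG_f$ resolves $\cN\otimes E$. Since (\ref{ev}) is bijective and $E$ has no higher cohomology, $D$ is exact at $f$. So the support of $D$ is contained in $\Af_1$.

Suppose that this support is not empty. Let $\eta$ be the generic point of one of its components, and let $\delta\geq1$ be the dimension of the zero locus at $\eta$. The complex $\cG_\eta$ has length $s$ and is exact outside a set of codimension $s-\delta$. By the acyclicity lemma its homology sheaves lie in degrees $0,\dots,\delta$. They have support of dimension $\leq\delta$, so the hypercohomology of $\cG_\eta$ lies in degrees $-\delta,\dots,\delta$. The fibre of $\cG_0$ has only $H^0$, which contributes to the quotient complex in degree $-1$. Thus the fibre of $D$ at $\eta$ has cohomology only in degrees $-\delta,\dots,\delta$. Over the regular local ring $\cO_{\Af,\eta}$, the complex $D$ is therefore represented by a free complex of length $\leq2\delta$ with nonzero homology of finite length. This forces $\dim\cO_{\Af,\eta}\leq2\delta$, contrary to (\ref{codim}).

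Hence $D$ is exact everywhere. At $f=0$ the differentials of $\cG_f$ vanish, so each of its terms in positive homological degree has no cohomology. This means that all shifts of $G_1,\dots,G_s$ belong to $\{m_1,\dots,m_s\}$. As $N$ is Cohen--Macaulay, both the minimal and the maximal shifts of $G$ increase strictly. So $m_p$ is the only shift of $G_p$.
\end{proof}

We record an application in whose hypothesis the resolution does not appear. The graded case is due to Schenzel \cite{S}, and the local question was studied by Elias and Iarrobino \cite{EI}.

\begin{Corollary}
Let $\mathfrak a\subset\mm^a$, $a\geq1$, be a Gorenstein ideal of codimension $s\geq2$ in a regular local ring $R$. Then
\[
e(R/\mathfrak a)\geq\binom{a+s-1}{s}+\binom{a+s-2}{s}.
\]
Equality holds if and only if $\gr(R/\mathfrak a)$ is Gorenstein with a pure resolution of type $(0,a,a+1,\dots,a+s-2,2a+s-2)$.
\end{Corollary}

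\begin{proof}
The resolution is self-dual, so $\varphi_1$ and $\varphi_s$ have entries in $\mm^a$. Hence $m_p\geq a+p-1$ for $p<s$, and $m_s\geq2a+s-2$. Apply (\ref{main}) and Theorem \ref{equality}.
\end{proof}

\section{Lower bounds for the higher Hilbert coefficients}

We keep the notation of Section 2. Following \cite{HZ}, put
\[
h_i(m_1,\dots,m_s)=\sum_{1\leq j_1\leq\dots\leq j_i\leq s}\ \prod_{k=1}^i\bigl(m_{j_k}-(j_k+k-1)\bigr).
\]

\begin{Theorem}\label{hilbert}
Assume that $K$ has characteristic zero, and let $i\leq d=\dim M$. If $i\leq2$, or if $\depth\gr M\geq d-1$, then
\[
e_i(M)\ \geq\ \beta_0\,\frac{m_1\cdots m_s}{(s+i)!}\,h_i(m_1,\dots,m_s).
\]
\end{Theorem}

\begin{proof}
By (\ref{main}) we may assume $i\geq1$. By \cite{EFW} there is a graded module $N$ of finite length over $\QQ[x_1,\dots,x_s]$ with pure resolution of type $(0,m_1,\dots,m_s)$. Put $\tau_t=\dim N_{\geq t}/\dim N_0$. We apply \cite[Theorem 1.1]{HZ}, which computes the Hilbert coefficients of modules with pure resolution, to a polynomial extension of $N$. It gives
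\begin{equation}\label{purecoeff}
\sum_{j\geq0}\binom j{i-1}\tau_{j+1}=\sum_{j\geq0}\binom ji\frac{\dim N_j}{\dim N_0}=\frac{m_1\cdots m_s}{(s+i)!}\,h_i(m_1,\dots,m_s).
\end{equation}
Let $y=y_1,\dots,y_d$ be general elements of $\mm$, and let $M'=M/yM$. Lemma \ref{tail} below, applied over $R/(y)$, shows that $\ell(\mm^tM')\geq\beta_0\tau_t$ for all $t$. In view of (\ref{purecoeff}) it is enough to find numbers $v_j\geq\ell(\mm^{j+1}M')$ with
\begin{equation}\label{vj}
e_i(M)=\sum_{j\geq0}\binom j{i-1}v_j.
\end{equation}
Formulas of this kind are well known, see \cite{RV}; we include the argument. Recall that if $\sum_j\ell(M/\mm^{j+1}M)t^j=Q(t)/(1-t)^{d+1}$, then $e_i(M)=Q^{(i)}(1)/i!$.

Suppose that $\depth\gr M\geq d-1$. Then the initial forms of $y_1,\dots,y_{d-1}$ are regular on $\gr M$, so $U=M/(y_1,\dots,y_{d-1})M$ has the same numerator $Q(t)$ as $M$. Put $H(j)=\ell(U/\mm^{j+1}U)$ and $v_j=\ell(\mm^{j+1}U/y_d\mm^jU)$. As $y_d$ is regular on $U$, we have $v_j=e(M)-H(j)+H(j-1)$. Thus $Q(t)=e(M)+(t-1)\sum_jv_jt^j$, which gives (\ref{vj}). Moreover, $\mm^{j+1}U/y_d\mm^jU$ maps onto $\mm^{j+1}M'$.

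This covers $d=1$, so we are left with $d\geq2$ and $i\leq2$. The sequence $y$ is superficial and regular on $M$. Hence reduction modulo $d-2$ of its elements preserves $e_0$, $e_1$ and $e_2$, and we may assume $d=2$. Then $\mm^{j+1}M:y_1=\mm^jM$ for $j\gg0$. Put $M_j=\bigcup_k(\mm^{j+k}M:_My_1^k)$. We have $M_j\supset\mm^jM$, with equality for $j\gg0$, and
\[
\mm M_j\subset M_{j+1},\qquad M_{j+1}:y_1=M_j.
\]
So the Koszul relation gives an exact sequence
\[
0\To M/M_{j-1}\To(M/M_j)^2\To(y)M/(y)M_j\To0.
\]
Put $H(j)=\ell(M/M_{j+1})$ and $v_j=\ell(M_{j+1}/(y)M_j)$. We obtain $v_j=e(M)-H(j)+2H(j-1)-H(j-2)$, and hence
\[
(1-t)^3\sum_{j\geq0}H(j)t^j=e(M)+(t-1)\sum_{j\geq0}v_jt^j.
\]
Since $H(j)=\ell(M/\mm^{j+1}M)$ for $j\gg0$, this proves (\ref{vj}) for $i=1,2$. Finally, the image of $M_{j+1}/(y)M_j$ in $M'$ contains $\mm^{j+1}M'$.
\end{proof}

The lemma on which this rests refines (\ref{main}), which is its case $t=0$.

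\begin{Lemma}\label{tail}
Let $R$ be a regular local ring containing $\QQ$, let $M$ have finite length, and let $(0,m_1,\dots,m_s)$ be strictly increasing and $0$-admissible for $\mm$. Then $\ell(\mm^tM)\geq\beta_0\tau_t$ for all $t\geq0$.
\end{Lemma}

\begin{proof}
Let $\cQ$ be the cokernel of $(X_1,\dots,X_s,z)\colon\cO(-1)\to\cO^{s+1}$ on $\PP^s_\QQ$. Let $E=S_\lambda\cQ$ be the Schur bundle for the partition with $\lambda_{s+1-p}=m_p-p$, and let $r$ be its rank. By Bott's theorem $E$ has roots $m_1,\dots,m_s$, see \cite[Section 6]{ES}. Its Hilbert polynomial is therefore $r\prod_p(j+m_p)/s!$, and $A=H^0(E)$ has dimension $r\,m_1\cdots m_s/s!$.

On the chart $z\neq0$ the first $s$ basis vectors trivialize $\cQ$. There $E=V\otimes\cO$ with $V=S_\lambda\QQ^s$. The group of scalings $(X:z)\mapsto(\gamma X:z)$ acts on $E$, and it acts on $V$ through a single character. Hence $A$ is a graded subspace of $V\otimes\QQ[X/z]$, say $A=\bigoplus_jA_j$.

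Run the proof of Theorem \ref{parameter} with $I=\mm$, $i=0$ and $\cE=E\otimes_\QQ R$. For $w\in F_0$ and $a\in A\subset L^0_0$, the element $w\otimes a$ lies in $Z$, and $\theta(w\otimes a)$ is its class in $W=(F_0/\mm F_0)\otimes_\QQ A$. The embedding in Lemma \ref{key}(a) now has target $V\otimes_\QQ M[z,z^{-1}]$. For $a\in A_j$ it sends $w\otimes a$ to $z^{-j}a(x_1,\dots,x_s)w$.

Let $B_t$ be the $T$-submodule of $H^0(C)$ generated by the $w\otimes a$ with $a\in A_{\geq t}$. It lies in $V\otimes(\mm^tM)[z,z^{-1}]$. By Lemma \ref{key}(c), the module $B_t/zB_t$ maps onto $(F_0/\mm F_0)\otimes A_{\geq t}$. So (\ref{count}) yields
\begin{equation}\label{tailA}
r\,\ell(\mm^tM)\geq\beta_0\dim A_{\geq t}.
\end{equation}

To find $\dim A_j$, apply the same construction to $N$, over the localization of $\QQ[x_1,\dots,x_s]$ at the origin. By parts (a) and (c) of Lemma \ref{key}, the map $N_0\otimes A_j\to V\otimes N_j$ is injective. Thus $\dim N_0\cdot\dim A_j\leq r\dim N_j$ for each $j$. Summed over $j$ the two sides agree, by the formula of Huneke and Miller. Hence they agree for each $j$. So $\dim A_{\geq t}=r\tau_t$, and (\ref{tailA}) is the assertion.
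\end{proof}

\begin{Remark}
The depth condition cannot be dropped for $i=3$. The following matrix is of a kind that occurs in Puthenpurakal's work on modules over hypersurfaces. Let $R=K[[x_1,x_2,x_3]]$, and let $M$ be the cokernel of
\[
\begin{pmatrix}x_1&x_2&x_3\\0&x_1^2&0\\0&0&x_1^2\end{pmatrix},
\]
with generators $w_1,w_2,w_3$. The submodule $U$ generated by $w_2$ and $w_3$ has the relations $x_1^3w_2$, $x_1^3w_3$ and $x_1^2(x_3w_2-x_2w_3)$. Since $\mm w_1\subset\mm^2U$, we have $\mm^jM=\mm^jU$ for $j\geq1$. Hence
\[
Q(t)=(1-t)^2+2(1+t)+t^2(2-t)=3+3t^2-t^3.
\]
Adjoining a variable gives a module of dimension $3$ with $e_3=-1$. But $s=m_1=1$, so the bound would be $0$.

We do not know whether Theorem \ref{hilbert} holds for $i\geq1$ when $K$ has positive characteristic.
\end{Remark}

\section{Bounds for arbitrary ideals}

We return to the setting of Section 1, with $I$ any $\mm$-primary ideal. Suppose that $R$ has prime characteristic and that $q$ is a power of it. Let $F^{[q]}$ be obtained from $F$ by raising all matrix entries to the $q$th power. By the theorem of Peskine and Szpiro \cite[8.2.7]{BH}, it resolves a module $M^{[q]}$, which is Cohen--Macaulay with the same support as $M$. Put
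\[
e_\infty(I,M)=\liminf_{q\to\infty}e(I,M^{[q]})/q^s.
\]
If $M$ has finite length, this is its Dutta multiplicity.

\begin{Theorem}\label{ideal}
Let $(c_0,\dots,c_s)$ be $i$-admissible for $I$.
\begin{enumerate}
\item[(a)] If $R$ has prime characteristic, then {\rm(\ref{general})} holds with $e_\infty(I,M)$ in place of $e(I,M)$.
\item[(b)] If $R$ is a complete intersection containing a field, then {\rm(\ref{general})} holds as stated.
\end{enumerate}
\end{Theorem}

\begin{proof}
We may assume that $R$ is complete, that $K$ is infinite, and that $c_p\neq c_i$ for $p\neq i$. Let $I_0$ be a parameter ideal which is a reduction of $I$, say $I^{b+1}=I_0I^b$. Then $I^{a+b}\subset I_0^a$ for all $a$.

(a) If the $d_{pj}$ are shifts of $F$ for $I$, then the $qd_{pj}-pb$ are shifts of $F^{[q]}$ for $I_0$. Put
\[
c'_p=qc_p\ \ (p<i),\qquad c'_i=qc_i-ib,\qquad c'_p=qc_p-sb\ \ (p>i).
\]
For $q\geq sb$ this sequence is nondecreasing, and it is $i$-admissible for $F^{[q]}$ and $I_0$. Multiplicities with respect to $I_0$ and $I$ agree. Apply Theorem \ref{parameter} to $M^{[q]}$, divide by $q^s$, and let $q$ tend to infinity.

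(b) Over a complete intersection of prime characteristic and dimension $n$, a module $U$ of finite length and finite projective dimension satisfies $\ell(U^{[q]})=q^n\ell(U)$, by a theorem of Dutta \cite{D}. Applying this at the minimal primes of $M$ and using the associativity formula, we get $e_\infty(I,M)=e(I,M)$. So (b) follows from (a) in prime characteristic.

Suppose that there is a counterexample of characteristic zero. Reducing modulo $\dim M$ general elements of $I_0$, as in the proof of Theorem \ref{parameter}, we may assume that $M$ has finite length. Write $R=S/(g)$, where $S$ is a regular local ring containing $\QQ$ with regular system of parameters $t=t_1,\dots,t_n$, and $g=g_1,\dots,g_{n-s}$. Lift to $S$ the matrices $\varphi_p$, generators $x=x_1,\dots,x_s$ of $I_0$, and generators $u$ of $I$ which include $x$. For a suitable $a$ the following conditions hold.
\begin{enumerate}
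\item[(i)] The elements $g$ and $u$ and the entries of the $\varphi_p$ lie in $(t)$. Moreover $(u)^{b+1}\subset(x)(u)^b+(g)$, and $t_k^a\in(g,x)$ for all $k$.
\item[(ii)] Modulo $(g)$, the $\varphi_p$ form a complex on which each $t_k^a$ is null-homotopic, and their entries lie in the powers of $(u)$ prescribed by the shifts.
\item[(iii)] The cokernel of $\varphi_1$ modulo $(g)$ has length $\leq\ell(M)$, and the module $(g,x)/(t_1^a,\dots,t_n^a)$ has length $\leq a^n-e(I,R)$.
\end{enumerate}
After introducing further unknowns, these conditions become finitely many polynomial equations with integer coefficients. For (iii), note that for submodules $U'\subset U$ of a free module, $\ell(U/U')\leq l$ holds if and only if there are $w_1,\dots,w_l$ with $U\subset U'+(w_1,\dots,w_l)$ and $t_kw_j\in U'+(w_1,\dots,w_{j-1})$ for all $j$ and $k$.

By Hochster's theorem on reduction to prime characteristic \cite[8.4.1]{BH}, the equations have a solution in a regular local ring $S'$ of prime characteristic in which $t'$ is a regular system of parameters. By (i), $R'=S'/(g')$ is a complete intersection of dimension $s$, and $(x')$ is a reduction of $I'=(u')R'$. By (ii) and the acyclicity lemma, the $\varphi_p'$ form the minimal resolution of an $R'$-module $M'$ of finite length, and $(c_0,\dots,c_s)$ is $i$-admissible for $I'$. By (iii) we have $\ell(M')\leq\ell(M)$ and $e(I',R')=\ell(S'/(g',x'))\geq e(I,R)$. So $M'$ is a counterexample of prime characteristic, which is impossible.
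\end{proof}

The sequence $(0,1,\dots,s)$ is $i$-admissible for $\mm$ for every $i$, and this gives the corollary below. For modules of finite length, Iyengar, Ma and Walker \cite{IMW} proved its first part over strict complete intersections and its second part over localizations of standard graded algebras. In prime characteristic the case $i=0$ also follows from the estimate of \cite{O}.

\begin{Corollary}
Let $M$ be a Cohen--Macaulay module of finite projective dimension $s$ over a complete intersection $R$ containing a field. Then
\[
\binom si\,e(M)\geq\beta_i\,e(R)\quad\text{for } i=0,\dots,s.
\]
Over every Cohen--Macaulay local ring of prime characteristic the same inequalities hold with $e_\infty(\mm,M)$ in place of $e(M)$.
\end{Corollary}

\begin{thebibliography}{99}

\bibitem{ABJ} H. Ananthnarayan, M. Batavia and O. Javadekar, Syzygies of associated graded modules, arXiv:2308.00654.

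\bibitem{BS} M. Boij and J. S\"oderberg, Graded Betti numbers of Cohen--Macaulay modules and the multiplicity conjecture, J. London Math. Soc. 78 (2008), 85--106.

\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem{D} S. P. Dutta, Frobenius and multiplicities, J. Algebra 85 (1983), 424--448.

\bibitem{EE} D. Eisenbud and D. Erman, Categorified duality in Boij--S\"oderberg theory and invariants of free complexes, J. Eur. Math. Soc. 19 (2017), 2657--2695.

\bibitem{EFW} D. Eisenbud, G. Fl\o ystad and J. Weyman, The existence of equivariant pure free resolutions, Ann. Inst. Fourier 61 (2011), 905--926.

\bibitem{ES} D. Eisenbud and F.-O. Schreyer, Betti numbers of graded modules and cohomology of vector bundles, J. Amer. Math. Soc. 22 (2009), 859--888.

\bibitem{EI} J. Elias and A. Iarrobino, The Hilbert function of a Cohen--Macaulay local algebra: extremal Gorenstein algebras, J. Algebra 110 (1987), 344--356.

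\bibitem{HK} J. Herzog and M. K\"uhl, On the Betti numbers of finite pure and linear resolutions, Comm. Algebra 12 (1984), 1627--1646.

\bibitem{HS} J. Herzog and H. Srinivasan, Bounds for multiplicities, Trans. Amer. Math. Soc. 350 (1998), 2879--2902.

\bibitem{HZ} J. Herzog and X. Zheng, Bounds for Hilbert coefficients, arXiv:0706.0400.

\bibitem{HM} C. Huneke and M. Miller, A note on the multiplicity of Cohen--Macaulay algebras with pure resolutions, Canad. J. Math. 37 (1985), 1149--1162.

\bibitem{IMW} S. B. Iyengar, L. Ma and M. E. Walker, Multiplicities and Betti numbers in local algebra via lim Ulrich points, arXiv:2104.10140.

\bibitem{O} OpenAI, Lech's multiplicity conjecture, preprint, September 2026, github.com/openai/math.

\bibitem{P} T. J. Puthenpurakal, On associated graded modules having a pure resolution, arXiv:1409.1762.

\bibitem{RS} M. E. Rossi and L. Sharifan, Minimal free resolution of a finitely generated module over a regular local ring, J. Algebra 322 (2009), 3693--3712.

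\bibitem{RV} M. E. Rossi and G. Valla, \emph{Hilbert functions of filtered modules}, Lecture Notes of the Unione Matematica Italiana 9, Springer, 2010.

\bibitem{S} P. Schenzel, \"Uber die freien Aufl\"osungen extremaler Cohen--Macaulay-Ringe, J. Algebra 64 (1980), 93--101.

\end{thebibliography}

\end{document}
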